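\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\frag}{frag}
\DeclareMathOperator{\sfrag}{sfrag}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\scl}{scl}
\newcommand{\cd}{\mathcal{C}^\dagger}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Fragmentation versus commutator length on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The commutator length of a surface diffeomorphism is at most twice
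  its fragmentation norm. We show that on a closed orientable surface
  of positive genus there is no bound in the other direction: single
  commutators can have arbitrarily large stable fragmentation norm.
  This follows from a bi-Lipschitz embedding of free groups, with
  their cancellation norms, into the diffeomorphism group. The proof
  uses the action on the fine curve graph, and also applies to
  products of zero entropy maps and to mapping class groups.
\end{abstract}

\section{Introduction}
\subsection*{Two Norms on the Diffeomorphism Group}
Let $S$ be a closed connected orientable surface, and let $\Diff_0(S)$
be the identity component of its group of smooth diffeomorphisms.
Every $f\in\Diff_0(S)$ is a product of diffeomorphisms with compact
support in open disks, and the least number of factors is the
\emph{fragmentation norm} $\frag(f)$. Every $f$ is also a product of
commutators, and the least number of these is the \emph{commutator
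length} $\cl(f)$. We write
\[ \sfrag(f)=\lim_{m\to\infty}\frac{\frag(f^m)}{m},\qquad
   \scl(f)=\lim_{m\to\infty}\frac{\cl(f^m)}{m} \]
for the stable versions.

Burago-Ivanov-Polterovich \cite{BIP} proved that
\begin{equation}\label{eq:bip}
  \cl(f)\leq 2\frag(f),
\end{equation}
and that both norms are bounded when $S$ is a sphere. In positive
genus both are stably unbounded. This is a theorem of
Bowden-Hensel-Webb \cite{BHW}, who introduced the \emph{fine curve
graph} and used it to construct quasi-morphisms. Their approach has
since been extended to non-orientable surfaces by Kimura-Kuno
\cite{KK} and B\"oke \cite{Boeke}, to maps preserving a subsurface by
Jia-Long \cite{JL}, and to area-preserving maps of the sphere by
Jia-Webb \cite{JW}.

\smallskip It is then natural to ask whether \eqref{eq:bip} can be
reversed up to constants. By Bavard duality \cite{Bavard}, the stable
form of this question asks whether quasi-morphisms compute $\sfrag$ up
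to a bounded factor. As far as we know, all previous lower bounds for
the fragmentation norm on $\Diff_0(S)$ come from quasi-morphisms. They
are therefore lower bounds for commutator length as well, and cannot
separate the two norms. We show that the answer is negative.

\begin{theorem}\label{thm:main}
  Let $S$ have genus at least $1$. There are $a,b\in\Diff_0(S)$ and
  $c>0$ so that for all $n,m\geq 1$, the map $[a^n,b^n]^m$ is not a
  product of fewer than $cnm$ homeomorphisms supported in disks. In
  particular,
  \[ \cl([a^n,b^n])=1\qquad\text{and}\qquad \sfrag([a^n,b^n])\geq cn. \]
\end{theorem}

Stably unbounded norms which are invisible to quasi-morphisms were
found earlier on infinite braid groups by Brandenbursky-K\k{e}dra
\cite{BK}, and on Hamiltonian groups of Euclidean space by Kawasaki
\cite{Kawasaki}. In those groups, stable commutator length vanishes
identically because supports can be displaced. Here it does not, and
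at least on the torus the gap cannot be seen on a single cyclic
subgroup.

\begin{proposition}\label{prop:torus}
  For $f\in\Diff_0(T^2)$ we have $\sfrag(f)>0$ if and only if
  $\scl(f)>0$.
\end{proposition}
\noindent We do not decide the corresponding statement in higher genus.

\subsection*{Free Groups in the Fragmentation Metric}
Theorem~\ref{thm:main} is a special case of a computation of the
fragmentation norm on an entire free subgroup. The \emph{cancellation
norm} $\|w\|_\times$ of a word $w$ in the free group
$F_q=\langle x_1,\ldots,x_q\rangle$ is the least number of letters
that have to be deleted from $w$ to leave a word representing the
identity.

\begin{theorem}[Free Subgroups]\label{thm:free}
  Let $S$ have genus at least $1$, and let $q\geq1$. There are an
  injective homomorphism $\iota\colon F_q\to\Diff_0(S)$ and a constant
  $c>0$ so that
  \[ c\,\|w\|_\times\leq\frag(\iota(w))\leq c^{-1}\|w\|_\times
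     \qquad\text{for all }w\in F_q. \]
  The lower bound also holds for factorisations into homeomorphisms
  supported in disks, and for factorisations into elements of
  $\Homeo_0(S)$ with zero topological entropy.
\end{theorem}

The asymptotic cones of a group with a conjugation-invariant norm are
again groups, and for commutator length they are abelian. The
fragmentation norm behaves in the opposite way.

\begin{corollary}\label{cor:words}
  Let $S$ have genus at least $1$. The values of any nontrivial word
  map on $\Diff_0(S)$ have unbounded fragmentation norm. Every
  asymptotic cone of $(\Diff_0(S),\frag)$ contains a non-abelian free
  group.
\end{corollary}
\noindent For Hofer's metric on surfaces of large genus, free
subgroups of asymptotic cones were constructed in \cite{AG} using
Floer theory.

\subsection*{Actions on Hyperbolic Graphs}
Surfaces enter only through the results of \cite{BHW}. Suppose that a
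group $G$ acts on a Gromov hyperbolic graph $X$ with base vertex $o$.
Let $\|g\|_X$ be the least $k$ so that $g$ is a product of $k$
elements of $G$ which do not act hyperbolically, and put
$\|g\|_X=\infty$ if there is no such $k$. We call a quasi-morphism
$\varphi\colon G\to\R^d$ \emph{controlled} if there is a constant $L$
with
\[ |\varphi(g)|\leq L\,d(o,go)+L\qquad\text{for all }g\in G. \]
The counting quasi-morphisms of Bestvina-Fujiwara \cite{BF} have this
property.

\begin{theorem}\label{thm:general}
  Let $\varphi\colon G\to\R^{2q}$ be a controlled homogeneous
  quasi-morphism, and suppose that
  $\varphi(a_1),\ldots,\varphi(a_{2q})$ are linearly independent. For
  every large enough $N$ there is a $c>0$ so that the homomorphism
  \[ \iota\colon F_q\to G,\qquad \iota(x_i)=a_{2i-1}^N\,a_{2i}^N, \]
  satisfies $\|\iota(w)\|_X\geq c\,\|w\|_\times$ for all $w\in F_q$.
\end{theorem}

The main step is the Folding Lemma~\ref{lem:folding}. It says that if
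$\|g\|_X=k$, then a geodesic from $o$ to $go$ can be folded onto
itself in a \emph{planar} pattern, with a total error linear in $k$. A
commutator only provides a pattern of genus one. Studying
factorisations through such patterns goes back to Culler \cite{Culler}
for free groups, and to Olshanskii \cite{Ol89}, who used minimal
diagrams on surfaces, for hyperbolic groups. We adapt this method to
actions with no discreteness at all. Quasi-morphisms are then used to
read off letters from the folded geodesic.

\section{Background}
We collect what is needed about the cancellation norm, hyperbolic
graphs and the fine curve graph.

\subsection{The cancellation norm}
Deleting a letter from a word has the effect of multiplying it by a
conjugate of some $x_i^{\pm1}$. In fact $\|w\|_\times$ depends only on
the group element, and equals its word length with respect to all
conjugates of the $x_i^{\pm1}$; see \cite{BGKM}. Recall also that a
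word written around a circle represents the identity exactly if its
letters can be joined in mutually inverse pairs by disjoint arcs in
the disk.

\begin{lemma}\label{lem:words}
  Let $n,m\geq 1$.
  \begin{enumerate}[i)]
  \item If $v\in F_q$ is nontrivial, then
    $\|v(x_1^n,\ldots,x_q^n)\|_\times\geq n$.
  \item We have $\|[x_1^n,x_2^n]^m\|_\times\geq \frac45nm$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Both words are concatenations of \emph{blocks} of $n$ equal letters.
  Suppose that some letters have been deleted and the others are
  joined by arcs as above. We may assume that there is at least one
  arc.

  For i), take $v$ reduced and consider an arc whose ends are as close
  as possible in the word. Its ends are inverse letters, so they lie
  in blocks which are neither equal nor adjacent. All letters between
  them have been deleted, and these include a whole block.

  \smallskip For ii), call the $4m$ points of the circle between
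  consecutive blocks \emph{turns}. Label the letters
  $x_1,x_2,x_1^{-1},x_2^{-1}$ by $0,1,2,3\in\Z/4$. The label increases
  by $1$ at each turn, and the labels at the two ends of an arc differ
  by $2$. Consider a complementary region of the arcs whose boundary
  contains $c$ arcs, $t$ turns and $u$ completely deleted blocks. Then
  \[ t\leq c+u\qquad\text{and}\qquad t+2c\equiv0 \pmod 4. \]
  If $c=1$ then $t\geq 2$, so $u\geq1$ and $t\leq 2u$. If $c=2$ then
  $t=0$ or $t\geq4$, and again $t\leq 2u$. If $c\geq3$ then
  $t\leq 3(c-2)+u$.

  Let $U$ be the total number of completely deleted blocks. The
  regions are the vertices of a tree, so the sum of $c-2$ over the
  regions with $c\geq3$ is less than the number of regions with $c=1$,
  which is at most $U$. Summing over all regions gives
  $4m\leq 2U+3U$.
\end{proof}

\subsection{Hyperbolic graphs}\label{subsec:hyp}
Throughout, $X$ is a connected $\delta$--hyperbolic graph with edges
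of length one, not necessarily locally finite. An isometry is
\emph{hyperbolic} if its stable translation length is positive. We use
the following standard facts, for which see \cite{CDP}.
\begin{enumerate}
\item Two quasi-geodesics with nearby endpoints fellow travel after a
  monotone reparametrisation, with uniform constants.
\item A path which is a quasi-geodesic of given quality on all
  subintervals of some large enough length is a quasi-geodesic of
  uniform quality.
\item There is an $R_0=R_0(\delta)$ so that every non-hyperbolic
  isometry moves some vertex by at most $R_0$.
\end{enumerate}
We also need an estimate for polygons which is linear in the number of
sides.

\begin{lemma}[Olshanskii]\label{lem:olshanskii}
  There are constants $r,A\geq1$, depending only on $\delta$, with the
  following property. If a geodesic $n$--gon in $X$ has perimeter
  greater than $An$, then there are vertices $u,u'$ of $X$ on two
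  different sides with $d(u,u')\leq r$, each at distance more than $r$
  from the ends of its side.
\end{lemma}
This is a consequence of \cite[Lemma~25]{Ol91} (see also
\cite[Lemma~3.9]{OOS}). That result says that if the perimeter exceeds
$An$, where $A\geq 3\cdot10^4\delta$, then two different sides contain
subsegments of length greater than $10^{-3}A$ whose endpoints are
$13\delta$--close. One takes $u,u'$ near the middle of these
subsegments, choosing first $r$ and then $A$.

\subsection{Quasi-morphisms from the fine curve graph}
Let $S$ have genus at least $1$. The vertices of the fine curve graph
$\cd(S)$ are the essential simple closed curves in $S$, not taken up
to isotopy. Two of them are adjacent if they are disjoint or, on the
torus, if they meet at most once. The graph is hyperbolic \cite{BHW}.
Curves which are sufficiently $C^0$--close have distance at most $2$,
and the subgraph of smooth curves is quasi-isometric to the whole
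graph; see \cite{BHMMW}. We take the base vertex $o$ to be smooth.

\begin{proposition}[{\cite{BHW}}]\label{prop:qm}
  For every $d$ there are a controlled homogeneous quasi-morphism
  $\varphi\colon\Homeo_0(S)\to\R^d$ and elements
  $a_1,\ldots,a_d\in\Diff_0(S)$ whose images under $\varphi$ are
  linearly independent.
\end{proposition}
Control is not part of the statements in \cite{BHW}, so we indicate
why it holds. That paper obtains infinitely many linearly independent
homogeneous quasi-morphisms on $\Diff_0(S)$ by applying \cite{BF} to
the graph of smooth curves. Each of them is the homogenisation of a
difference of two functions taking values in $[0,d(o,go)]$, and so it
is controlled. It is also shown in \cite{BHW} that homogeneous
quasi-morphisms extend $C^0$--continuously to $\Homeo_0(S)$. If
diffeomorphisms $f_j$ converge to a homeomorphism $f$, then
$d(f_jo,fo)\leq2$ for large $j$. Hence the extensions are controlled
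as well.

\section{The Folding Lemma}\label{sec:folding}
In this section $G$ is any group acting on $X$. The constants $r,A$
are those of Lemma~\ref{lem:olshanskii}, and we put
$R=\max(R_0,2r)$.

\begin{definition}
  Two subsegments $I,J$ of an oriented geodesic are
  \emph{$C$--matched} if some $h\in G$ takes the initial and terminal
  points of $I$ to within $C$ of the terminal and initial points of
  $J$, respectively.

  A family of pairs of subsegments of a geodesic or a polygon is
  \emph{planar} if all the subsegments have disjoint interiors, and no
  two pairs $(I,J)$, $(I',J')$ are linked, i.e.\ they never occur in
  an alternating order such as $I,I',J,J'$.
\end{definition}

\begin{lemma}[Folding Lemma]\label{lem:folding}
  There is a constant $C=C(\delta)$ so that the following holds.
  Suppose that $g$ is a product of $k\geq1$ non-hyperbolic elements of
  $G$, and let $p$ be a geodesic from $o$ to $go$. Then $p$ has a
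  planar family of at most $Ck$ pairs of $C$--matched subsegments,
  whose complement in $p$ has length at most $Ck$.
\end{lemma}

For the stable statement in Theorem~\ref{thm:main} it is essential
that the matching constant does not depend on $k$. We will build a
polygon with side $p$ whose other long sides are paired by elements of
$G$, and match segments by crossing this polygon. Each crossing costs
an additive error, so we choose the polygon in such a way that two
crossings always suffice.

\smallskip Let $P$ be a geodesic polygon whose corners are vertices of
$X$. We regard it as a map from the boundary of a disk. A \emph{chord}
of $P$ is a pair of vertices on different sides which are at distance
at most $r$ in $X$, each at distance more than $r$ from the ends of
its side. A \emph{band} is a pair of subsegments of two different
sides so that the initial point of each forms a chord with the
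terminal point of the other.

\begin{lemma}\label{lem:bands}
  If $P$ has $n$ sides, then it has a planar family of at most $5n$
  bands whose complement has length at most $11An$.
\end{lemma}
\begin{proof}
  Choose a maximal family of chords which can be drawn as pairwise
  disjoint arcs in the disk. Realising the chords by geodesics, each
  complementary region becomes a geodesic polygon. Call a region a
  \emph{strip} if it has exactly two chords and no corner of $P$ on
  its boundary.

  A region which is not a strip and has at most two chords contains a
  corner of $P$. There are at most $n$ of these, and they include the
  leaves of the dual tree. The regions with at least three chords
  therefore have at most $3n$ chord sides in total. Altogether, the
  regions other than strips have at most $5n$ chord sides, and at most
  $n+2\cdot 5n=11n$ sides.

  \smallskip We claim that the perimeter of each region is at most $A$
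  times its number of sides. Otherwise Lemma~\ref{lem:olshanskii}
  gives vertices $u,u'$ on two of its sides. These sides are longer
  than $2r$, so they are subsegments of $P$. They do not lie in the
  same side of $P$, since that side is geodesic and we would have
  $d(u,u')>2r$. Thus $u,u'$ form a new chord, contradicting
  maximality.

  Each maximal union of adjacent strips is a band. It is bounded by
  chord sides of regions which are not strips, so there are at most
  $5n$ such bands. The claim bounds the length of their complement.
\end{proof}

Next we describe the polygons to which this will be applied.

\begin{definition}
  A \emph{$k$--diagram} for $g\in G$ consists of the following.
  \begin{enumerate}
  \item A compact connected planar surface $\Sigma$, with one
    \emph{outer} boundary circle and between $1$ and $k$ \emph{inner}
    ones, and a marked point on each boundary circle.
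  \item A flat bundle over $\Sigma$ with fibre $X$, given by a
    homomorphism $\pi_1(\Sigma)\to G$ which sends the outer circle to
    $g$. Here the base point is the outer marked point.
  \item An embedded tree $T\subset\Sigma$ without vertices of valence
    two, whose leaves are exactly the marked points, and which meets
    $\partial\Sigma$ only there.
  \item A vertex in the fibre over each vertex of $T$, equal to $o$
    over the outer marked point.
  \end{enumerate}
  The \emph{length} of an edge of $T$, or of a boundary circle, is the
  distance between the points chosen over its two ends, compared by
  parallel transport along it. We require that every inner circle has
  length at most $R$. The \emph{length of the diagram} is the sum of
  the lengths of the edges of $T$.
\end{definition}

A factorisation of $g$ into $k$ non-hyperbolic elements gives a
$k$--diagram. Indeed, it defines a homomorphism from the fundamental
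group of the $k$--holed disk. We take any tree as in (3), and use fact
(3) of Section~\ref{subsec:hyp} to choose the points over the inner
marked points.

Cutting $\Sigma$ along $T$ gives a disk, over which the bundle is
trivial. Choose a geodesic realising the length of each edge and each
inner circle, and use $p$ for the outer circle. The boundary of the
disk then becomes a geodesic polygon $P$ in $X$. It has the side $p$,
at most $k$ \emph{short sides} of length at most $R$, and two
\emph{tree sides} for each edge of $T$. The two tree sides of an edge
differ by an element of $G$, and $P$ runs through them in opposite
directions. As $T$ has at most $2k-1$ edges, $P$ has at most $5k$
sides.

\begin{lemma}\label{lem:minimal}
  If a $k$--diagram has least length among all $k$--diagrams for $g$,
  then no chord of its polygon joins two tree sides.
\end{lemma}
\begin{proof}
  Suppose that $u,u'$ is such a chord. Let $\bar u,\bar u'$ be the
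  corresponding points of $T$, which lie in the interiors of edges
  $e,e'$. The chosen geodesics provide a vertex in the fibre over each
  of them. Draw the chord as a path $\kappa$ in $\Sigma$ with embedded
  interior disjoint from $T$. Its length, in the sense above, is at
  most $r$.

  \smallskip Suppose first that $e\neq e'$, or that $e=e'$ and the two
  points are more than $r$ apart along $e$. Then the path in $T$ from
  $\bar u$ to $\bar u'$ begins with a subsegment of $e$ of length more
  than $r$, ending either at $\bar u'$ or at a vertex of valence at
  least three. Remove the interior of this subsegment and add
  $\kappa$. The result is an embedded tree with the same leaves and
  smaller length. Suppressing its vertices of valence two does not
  increase the length, by the triangle inequality. This contradicts
  minimality.

  \smallskip Otherwise $e=e'$, and the two points are at most $r$
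  apart along $e$. The path $\kappa$ and the subsegment of $e$ between
  them form an embedded circle of length at most $2r\leq R$. Since the
  chord joins two different sides of $P$, the path $\kappa$ leaves $e$
  on one side and returns on the other. The two remaining parts of $T$
  therefore lie on different sides of this circle.

  Discard the side which does not contain the outer boundary. It
  contains a leaf of $T$, and hence an inner boundary circle. We
  obtain a $k$--diagram in which the new circle is an inner boundary,
  marked at the point where it meets the remaining tree. A part of $e$
  of length more than $r$ has been discarded, which again contradicts
  minimality.
\end{proof}

\begin{proof}[Proof of the Folding Lemma~\ref{lem:folding}]
  Lengths of diagrams are non-negative integers, so there is a
  $k$--diagram for $g$ of least length. Apply Lemma~\ref{lem:bands} to
  its polygon $P$. This gives at most $25k$ bands, whose complement
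  has length at most $55Ak$. The lengths of the two segments of a band
  differ by at most $2r$. If we discard the bands which involve a
  short side, the complement therefore has length at most $C_1k$,
  where $C_1=55A+2R+50r$.

  By Lemma~\ref{lem:minimal}, every remaining band consists of a
  segment $I\subset p$ and a segment $J$ of a tree side. Let
  $\beta\colon J\to I$ be the affine bijection which reverses the
  orientation of $P$. As $I$ and $J$ are geodesics with $r$--close
  endpoints, $\beta$ moves points by at most some $r'=r'(\delta)$.
  Moreover, $\beta$ increases the length of any subset of $J$ by at
  most $2r$.

  \smallskip Now fix an edge $e$ of $T$. The bands on each of its two
  tree sides give a family of subsegments of $e$ with disjoint
  interiors. For every non-degenerate intersection $K$ of a member of
  the first family with a member of the second, take the pair
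  \[ \big(\beta(K),\beta'(K)\big), \]
  where $\beta,\beta'$ are the maps of the two bands. The number of
  these intersections is at most the number of members of the two
  families together. Running over all edges, we get at most $25k$
  pairs of subsegments of $p$, with disjoint interiors.

  The map from $\beta(K)$ to $\beta'(K)$ is composed of $\beta^{-1}$,
  the element of $G$ pairing the two tree sides, and $\beta'$. Each of
  the three reverses the orientation of $P$, so the pair is
  $2r'$--matched.

  Apart from finitely many points, a point of a segment $J$ which lies
  in no $K$ corresponds to a point of the opposite tree side which
  lies in no band. These points have total length at most $C_1k$.
  Hence the part of $p$ which is not covered by our pairs has length
  at most $2C_1k+50rk$.

  \smallskip Finally, draw the bands as disjoint rectangles in the
  disk, foliated by arcs from $y$ to $\beta(y)$. For each $K$, the two
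  subrectangles over $K$ glue to a rectangle in $\Sigma$ with ends
  $\beta(K)$ and $\beta'(K)$ on the outer circle. These rectangles
  have disjoint interiors. Since $\Sigma$ is planar, no two pairs are
  linked.
\end{proof}

\section{Constructing Undistorted Free Subgroups}\label{sec:free}
We now prove Theorem~\ref{thm:general}. After a linear change of
coordinates we may assume that $\varphi(a_i)=e_i$ is the standard
basis of $\R^{2q}$. Let $D$ be the defect of $\varphi$.

Call a word $W=z_1\cdots z_m$ in the letters $a_i^{\pm1}$
\emph{alternating} if consecutive letters always have different
indices $i$. Given $N$ and an integer $0\leq t\leq mN$, let $W_t\in G$
be the product of the first $t$ letters of $z_1^N\cdots z_m^N$, and
let $\gamma(t)\in\Z^{2q}$ be the sum of the values of $\varphi$ on
these letters. We call $[(j-1)N,jN]$ the \emph{span} of $z_j$. Thus
$\gamma$ is a lattice path which moves in the direction $\varphi(z_j)$
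on the span of $z_j$, and turns by a right angle between consecutive
spans. If $[t,t']$ is covered by $l$ spans, then homogeneity gives
\begin{equation}\label{eq:gamma}
  \big|\varphi(W_t^{-1}W_{t'})-(\gamma(t')-\gamma(t))\big|\leq lD.
\end{equation}

\begin{lemma}\label{lem:qg}
  There is a $\lambda$ so that for all large $N$ and all alternating
  words $W$, the path $t\mapsto W_to$ is a
  $(\lambda,\lambda)$--quasi-geodesic.
\end{lemma}
\begin{proof}
  Since $\varphi$ is controlled and $\varphi(a_i)\neq 0$, each $a_i$
  is hyperbolic. Suppose that two letters $z,z'$ with different
  indices had the same attracting point in $\partial X$. Then for
  every $n\geq0$ there would be an $n'$ with $d(z^no,z'^{\,n'}o)$
  bounded independently of $n$. By control,
  $n\varphi(z)-n'\varphi(z')$ would be bounded, which is impossible.

  So the $4q$ letters have distinct attracting points. Hence the union
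  of the rays $(z^no)_{n\geq0}$ and $(z'^{\,n}o)_{n\geq0}$ is a
  quasi-geodesic whenever $z\neq z'$. Every subpath of $t\mapsto W_to$
  with at most $N$ steps is a translate of a part of one of these
  finitely many quasi-geodesics. The lemma follows from fact (2) of
  Section~\ref{subsec:hyp}.
\end{proof}

Let $p$ be a geodesic from $o$ to $W_{mN}o$. It is within Hausdorff
distance $M$ of the path $t\mapsto W_to$, where $M$ is independent of
$N$ and $W$. For each letter $z_j$ choose a \emph{mark} on $p$ within
distance $M$ of $W_{jN}o$. If $N$ is large, then the marks occur in
order and are at least $1$ apart. For a subsegment $I\subset p$, let
$W(I)$ be the subword of $W$ formed by the letters whose marks lie in
the interior of $I$.

The next lemma shows that matched segments spell inverse words, even
though the element which matches them is an arbitrary element of $G$.

\begin{lemma}[Reading Lemma]\label{lem:reading}
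  Given $C$, for every large enough $N$ there is a $K_0$ so that the
  following holds for all alternating words $W$. If $I,J\subset p$ are
  $C$--matched, then $W(I)$ and $W(J)$ become mutually inverse after
  deleting at most $K_0$ letters from their ends.
\end{lemma}
\begin{proof}
  The lengths of $I$ and $J$ differ by at most $2C$, so we may assume
  that both are long compared to $N$. Choose integer intervals $[s,t]$
  and $[s',t']$ so that $W_so,W_to$ are within $M$ of the endpoints of
  $I$, and $W_{s'}o,W_{t'}o$ are within $M$ of those of $J$. Let
  $h\in G$ match $I$ with $J$. In what follows, the constants
  $B,B',E,E'$ do not depend on $N$ or $W$.

  By Lemma~\ref{lem:qg} and fellow travelling, there is a
  non-increasing map of integer intervals
  $\theta\colon[s,t]\to[s',t']$ with $\theta(s)=t'$, $\theta(t)=s'$ and
  \[ d(hW_\tau o,W_{\theta(\tau)}o)\leq B\qquad\text{for all }\tau. \]
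  Using Lemma~\ref{lem:qg} again, consecutive values of $\theta$
  differ by at most some $B'$. Write
  $hW_\tau=W_{\theta(\tau)}\varepsilon_\tau$. Then $\varepsilon_\tau$
  moves $o$ by at most $B$, so $\varphi(\varepsilon_\tau)$ is bounded,
  and
  \[ W_{\theta(\tau)}^{-1}W_{\theta(\tau')}
     =\varepsilon_\tau\,W_\tau^{-1}W_{\tau'}\,\varepsilon_{\tau'}^{-1}. \]
  If $\tau,\tau'$ lie in a single span, then the interval between
  $\theta(\tau)$ and $\theta(\tau')$ is covered by at most $B'+2$
  spans. In this case \eqref{eq:gamma} gives
  \begin{equation}\label{eq:read}
    \big|\big(\gamma(\theta(\tau'))-\gamma(\theta(\tau))\big)
    -\big(\gamma(\tau')-\gamma(\tau)\big)\big|\leq E.
  \end{equation}

  \smallskip Put $E'=2(E+B')$ and assume that $N>2E'$. Let $z_j$ be a
  letter whose span lies in $[s,t]$, let $i$ be its index, and
  consider the interval
  \[ Q=[\theta(jN),\theta((j-1)N)]. \]
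  By \eqref{eq:read}, on $Q$ the path $\gamma$ stays within $E+B'$ of
  a line parallel to $e_i$. Hence $Q$ overlaps the span of any letter
  of index different from $i$ in length at most $E'$, and in
  particular contains no such span. As $W$ is alternating, $Q$
  overlaps at most one span of index $i$.

  On the other hand, by \eqref{eq:read} the total displacement of
  $\gamma$ on $Q$ is within $E$ of $-N\varphi(z_j)$. So $Q$ overlaps
  the span of a letter $z_{j'}=z_j^{-1}$ in length at least $N-E$, and
  \[ |\theta(jN)-(j'-1)N|\leq E',\qquad
     |\theta((j-1)N)-j'N|\leq E'. \]
  If the span of $z_{j+1}$ also lies in $[s,t]$, these inequalities
  and $N>2E'$ force $(j+1)'=j'-1$.

  \smallskip Thus the subword formed by the letters $z_j$ with span in
  $[s,t]$ is inverse to the subword formed by the corresponding
  letters $z_{j'}$. The union of the spans of the latter is an
  interval whose endpoints are within $B'N+E'$ of $s'$ and $t'$. The
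  two subwords therefore differ from $W(I)$ and $W(J)$ by a bounded
  number of letters at the ends. Shortening both of them
  simultaneously by a bounded number of letters, we obtain mutually
  inverse subwords of $W(I)$ and $W(J)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
  Let $C$ be the constant of the Folding Lemma. Take $N$ large enough
  for the two lemmas above, and let $K_0$ be given by the Reading
  Lemma.

  Let $w\neq1$ be a reduced word, and let $W$ be obtained from it by
  substituting $a_{2i-1}a_{2i}$ for $x_i$. Then $W$ is alternating,
  say of length $m$, and $\iota(w)=W_{mN}$. For large $N$ this element
  is nontrivial by Lemma~\ref{lem:qg}. Suppose that it is a product of
  $k\geq1$ non-hyperbolic elements, and apply the Folding Lemma to the
  geodesic $p$.

  The complement of the interiors of the matched segments consists of
  at most $2Ck+1$ closed intervals of total length at most $Ck$. It
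  therefore contains at most $3Ck+1$ marks, and we delete the
  corresponding letters from $W$. For each matched pair we delete at
  most $K_0$ further letters, as in the Reading Lemma. What remains is
  a concatenation of subwords which come in mutually inverse pairs, no
  two of them linked. Such a word is trivial in the free group on the
  symbols $a_i$. Hence
  \[ \|W\|_\times\leq (K_0+3)Ck+1. \]
  The homomorphism of free groups which sends $a_{2i-1}$ to $x_i$ and
  $a_{2i}$ to $1$ takes $W$ to $w$, and does not increase the
  cancellation norm. So $k\geq c\,\|w\|_\times$ with
  $c=((K_0+3)C+1)^{-1}$.
\end{proof}

\section{Applications to Surfaces}
We now specialise to $G=\Homeo_0(S)$ and $X=\cd(S)$.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
  By Proposition~\ref{prop:qm} we can apply Theorem~\ref{thm:general}
  with $a_1,\ldots,a_{2q}\in\Diff_0(S)$. A homeomorphism supported in
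  a disk fixes an essential curve, and so it is not hyperbolic.
  Neither is an element of $\Homeo_0(S)$ with zero entropy, because
  hyperbolic elements are isotopic to pseudo-Anosov maps relative to a
  finite invariant set (\cite{BHMMW} for the torus, \cite{GM} in
  higher genus). This proves all the lower bounds, and with them
  injectivity.

  For the upper bound, $\iota(w)$ is a product of $\|w\|_\times$
  conjugates of the elements $\iota(x_i)^{\pm1}$, and the
  fragmentation norm is invariant under conjugation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $q=2$ in Theorem~\ref{thm:free}, put $a=\iota(x_1)$ and
  $b=\iota(x_2)$, and apply Lemma~\ref{lem:words}~ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:words}]
  Put $b_i=\iota(x_i)$. By Lemma~\ref{lem:words}~i), every nontrivial
  $v\in F_q$ satisfies
  \[ \frag\big(v(b_1^n,\ldots,b_q^n)\big)\geq cn, \]
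  which is the first claim. Consider an asymptotic cone with scaling
  factors $n_j\to\infty$, which we may take to be integers. The
  sequences $(b_i^{n_j})_j$ define elements of the cone, and by the
  same inequality they satisfy no nontrivial relation.
\end{proof}

\begin{remark}
  Theorem~\ref{thm:general} also applies to the mapping class group of
  a closed surface of genus at least $2$, acting on the usual curve
  graph. The quasi-morphisms are provided by \cite{BF}, and periodic
  and reducible classes are not hyperbolic. Hence there are mapping
  classes $a,b$ and $c>0$ so that $[a^n,b^n]^m$ is not a product of
  fewer than $cnm$ periodic or reducible classes.
\end{remark}

\section{Cyclic Subgroups on the Torus}
It remains to prove Proposition~\ref{prop:torus}. We work with the
graph of smooth curves on the flat torus, and take the base vertex $o$
to be a straight curve.

\begin{lemma}\label{lem:upper}
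  There is a constant $C_0$ so that $\frag(f)\leq C_0(d(o,fo)+1)$ for
  all $f\in\Diff_0(T^2)$.
\end{lemma}
\begin{proof}
  Suppose first that $u\in\Diff_0(T^2)$ preserves an essential smooth
  curve $\alpha$. Write $u=u_1u_2$, where $u_1$ is the end of an
  isotopy supported in an annulus around $\alpha$, and $u_2$ is the
  identity near $\alpha$. Since $u_2$ acts trivially on homology, it
  is isotopic to the identity with compact support in the annulus
  $T^2\setminus\alpha$. By \cite{BIP}, every conjugation-invariant
  norm is bounded on the identity component of the group of compactly
  supported diffeomorphisms of an open annulus. So $\frag(u)$ is
  bounded by a universal constant. The same holds for translations,
  each of which is a product of two maps preserving straight curves.

  Now join $o$ to $fo$ by smooth curves $\alpha_0,\ldots,\alpha_n$,
  with $n$ at most linear in $d(o,fo)+1$, so that consecutive curves
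  are disjoint or cross once transversely. We construct
  $f_i\in\Diff_0(T^2)$ so that $f_i(\alpha_i)$ is straight, starting
  with $f_0=\mathrm{id}$. Given $f_i$, there is a
  $u_i\in\Diff_0(T^2)$ which preserves $f_i(\alpha_i)$ and takes
  $f_i(\alpha_{i+1})$ to a straight curve, and we put
  $f_{i+1}=u_if_i$. Finally, $f_nf$ takes $o$ to a parallel straight
  curve, so up to a translation it preserves $o$. The lemma follows
  from the first paragraph.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torus}]
  If $\scl(f)>0$ then $\sfrag(f)>0$ by \eqref{eq:bip}. Suppose that
  $\scl(f)=0$. If $f$ is not hyperbolic, then $\sfrag(f)=0$ by
  Lemma~\ref{lem:upper}.

  If $f$ is hyperbolic, we use \cite[Proposition~5]{BF}. It gives a
  quasi-morphism which is unbounded on the powers of $f$, unless
  arbitrarily long segments of the quasi-axis $(f^no)_{n\in\Z}$ can be
  moved uniformly close to the quasi-axis, with reversed orientation,
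  by elements of $\Diff_0(T^2)$. As $\scl(f)=0$, the latter must be
  the case.

  Recall that $d(o,f^no)$ differs by a bounded amount from $|n|$ times
  the stable translation length. After multiplying the reversing
  elements by powers of $f$ on both sides, we thus find a constant $B$
  and, for each $n\geq 1$, an element $h_n$ with
  \[ d(h_no,o)\leq B,\qquad d(h_nf^no,f^{-n}o)\leq B. \]
  Both $h_n$ and $h_n'=f^nh_nf^n$ move $o$ by at most $B$, and
  \[ f^{2n}=h_n'\cdot f^{-n}h_n^{-1}f^{n}. \]
  Lemma~\ref{lem:upper} gives $\frag(f^{2n})\leq 2C_0(B+1)$ for all
  $n$, and so $\sfrag(f)=0$.
\end{proof}

\end{document}
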